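# An Almost Linear Bound for Directed Cycle Packing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Younger conjectured in 1973, and Reed, Robertson, Seymour and Thomas proved in 1996, that a digraph without $k$ disjoint directed cycles can be made acyclic by deleting at most $f(k)$ vertices, for some function $f$. It is known that $f(k)=\Omega(k\log k)$. The upper bound was first non-elementary, then a power tower, and very recently became a polynomial of degree about $2\cdot10^7$.

In this paper, we prove that $f(k)=k^{1+o(1)}$, which determines the exponent. It follows that the integrality gap of directed cycle packing is subpolynomial.

The proof partitions the support of a fractional cycle packing into blocks and shows that the blocks can always be made smaller at negligible loss. One ingredient is that every permutation of length $n$ contains a pattern with $n^{1-o(1)}$ cycles.

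## 1 Introduction

Erdős and Pósa [6] proved that an undirected graph without $k$ disjoint cycles has a feedback vertex set of size $O(k\log k)$. For a digraph $D$, let $\nu(D)$ be the maximum number of vertex-disjoint directed cycles, and let $\tau(D)$ be the minimum size of a vertex set meeting all directed cycles. Younger [18] conjectured that $\tau$ is bounded by a function of $\nu$. Reed, Robertson, Seymour and Thomas [16] confirmed this with a non-elementary function. From below, there are digraphs with $\tau=\Omega(\nu\log\nu)$; see [16, 17].

Progress on the upper bound has gone hand in hand with progress on the Directed Grid Theorem of Kawarabayashi and Kreutzer [10]. Hatzel, Kreutzer, Milani and Muzi [8, 9] introduced paths and cycles of well-linked sets. They obtained power towers of height 8 for cycle packing and of height 22 for the grid theorem, and asked whether cycle packing admits a polynomial bound. Campos, Ibiapina, Lopes, Nogueira and Sau [2] recently announced a polynomial grid theorem, which gives $\tau=O(\nu^{20\,031\,569})$.

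Even the known relaxations lose a polynomial factor. Masařík et al. [15] obtain $O(k^6)$ if every vertex may lie on two cycles, and $O(k^4)$ if it may lie on four. Galby, Sharma and van der Steenhoven [7] obtain $O(k^4)$ for arc-disjoint cycles in Eulerian digraphs.

We show that the correct exponent is one, without any relaxation.

**Theorem 1.1.** *For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that every digraph $D$ satisfies $\tau(D)\le C_\varepsilon\,\nu(D)^{1+\varepsilon}$.*

The grid theorem cannot give such a bound. A cylindrical grid of order $k$ has only $k$ disjoint cycles, while forcing one requires directed treewidth $\Omega(k^2\log k)$; see [2]. We work instead with a *system*: a large fractional cycle packing together with a partition into blocks, such that a typical cycle meets few blocks. If the blocks are small, disjoint cycles can be picked greedily. We therefore take a counterexample to Theorem 1.1 and a system in it whose blocks are as small as possible.

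The first half of the proof (Theorem 4.1) finds a *closed chain* in this system. This is a variant of a cycle of well-linked sets, and we obtain it at a subpolynomial loss. The second half (Theorem 6.1) turns a closed chain into a system with smaller blocks, which is a contradiction.

In the second half, we have to cope with the permutation induced by the back-linkage. The usual tool for this, the Erdős–Szekeres Theorem, loses a square root. We replace it by the following statement.

**Theorem 1.2.** *Every permutation of length $n$ contains a pattern that, viewed as a permutation, has $n^{1-o(1)}$ cycles.*

The paper is organised as follows. Section 2 collects tools and defines systems. Section 3 develops the theory of chains, and Section 4 constructs a closed chain. We prove Theorem 1.2 in Section 5 and Theorem 1.1 in Section 6. Section 7 lists open questions.

### 1.1 Consequences

**Corollary 1.3.** *Let $\varepsilon>0$ and let $D$ be a digraph on $N$ vertices.*

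1. *If $D$ has no $k$ arc-disjoint cycles, then some $C_\varepsilon k^{1+\varepsilon}$ arcs meet all its cycles.*
2. *If $D$ has directed treewidth $w$, then it has $w^{1-o(1)}$ disjoint cycles.*
3. *The fractional relaxation of $\nu(D)$ has value at most $N^{o(1)}\nu(D)$. In particular, the number $\nu(D)$ can be approximated within a factor $N^{o(1)}$ in polynomial time.*

*Proof.* For the first statement, apply Theorem 1.1 to the line digraph. The other two follow since directed treewidth and the fractional packing number are both at most $\tau(D)$. ∎

The first statement improves the exponent 4 of [7] to $1+o(1)$ and removes the Eulerian hypothesis. The third should be compared with the factor $O(\sqrt N)$ of Krivelevich et al. [13].

## 2 Preliminaries

Paths, walks and cycles are directed. A *linkage* is a set of vertex-disjoint paths. We omit floors and ceilings where they do not matter.

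**Flows.** A *flow* is a family of walks with non-negative weights. Its *value* is the total weight. The *load* of an arc or vertex is the total weight passing through it, counted with multiplicity. Unless stated otherwise, load refers to arcs, and parallel arcs are distinct.

To *round* a flow is to apply the integrality theorem for network flows. This gives an integral flow in the same support. It respects integral bounds on arcs, on vertices and on disjoint groups of sources or sinks, and does not increase a given linear cost. Rounding may change which source is joined to which sink.

For a multidigraph $G$, let $\operatorname{fas}(G)$ be the minimum number of arcs meeting all cycles. Let $\nu^*(G)$ be the maximum value of a flow of closed walks with load at most 1.

**Theorem 2.1** (Seymour [17])**.** *We have $\nu^*(G)\le\operatorname{fas}(G)=O(\nu^*(G)\log^2(\nu^*(G)+2))$.*

**Theorem 2.2** (Kratsch and Wahlström [12])**.** *For sets $A,B$ of at most $c$ vertices in a digraph, there is a set of $O(c^3)$ vertices that contains a minimum $A'$-$B'$-separator for all $A'\subseteq A$ and $B'\subseteq B$. Separators may contain terminals.*

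**Theorem 2.3** (Chen et al. [4])**.** *Suppose that given demands at the vertices of a digraph can be routed to a set of $k$ sinks with vertex load at most $C$. Then they can be routed with vertex load at most $(1+\ln k)C$ so that all flow leaving a vertex uses a single arc.*

**Lemma 2.4.** *Given $N$ ordered pairs of vertices in a multidigraph and $C>0$, there are arc lengths of total at most $N/C$ with the following property. One unit can be sent simultaneously between all given pairs at distance less than 1, with load at most $C$.*

*Proof.* Maximise the total flow subject to load at most $C$ and at most one unit per pair. The dual minimises $C\sum y_e+\sum u_p$ subject to $u_p\ge1-\operatorname{dist}_y(p)$ and non-negativity. Its optimum is at most $N$. If $\operatorname{dist}_y(p)<1$, then $u_p>0$, so $p$ receives a full unit by complementary slackness. ∎

**Expanders.** We use the main step of the cut-matching game.

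**Lemma 2.5** (Khandekar, Rao and Vazirani [11])**.** *Let $N$ be even and let $p_1,\dots,p_N$ be vectors with mean $\bar p$. There is a bisection of $[N]$ such that every perfect matching across it satisfies $\sum_{ij}\|p_i-p_j\|^2=\Omega(1/\log N)\sum_i\|p_i-\bar p\|^2$.*

Start with the $N$ unit vectors. In each round, take this bisection, let an adversary name two perfect matchings across it, and replace the vectors by the $N$ averages of matched pairs. The potential $\sum\|p_i-\bar p\|^2$ is multiplied by $1-\Omega(1/\log N)$. After $O(\log^2N)$ rounds, all entries lie between $1/(2N)$ and $2/N$.

In particular, the adversary may name a permutation $\pi$ exchanging the two sides in each round. We call the digraph formed by all the arcs $(i,\pi(i))$ an *expander*. It has degree $O(\log^2N)$, and the lazy random walk sends $1/N$ between all ordered pairs with load at most 1. Hence, it has at least $|X||Y|/N$ arcs from $X$ to $Y$ for every partition $(X,Y)$, and its feedback arc number is at least $N/4$.

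**Lemma 2.6.** *Let $U$ be a large set of vertices of a multidigraph $H$ and let $\varphi\le1$. Suppose that every partition of $V(H)$ with at least $|U|/8$ vertices of $U$ on each side has at least $\varphi|U|$ arcs in each direction. Then an expander on at least half of $U$ can be realised by paths of $H$ with load $O(\varphi^{-1}\log^2|U|)$.*

*Proof.* Start with $W=V(H)$. Suppose $W$ has a partition $(W_1,W_2)$ with fewer than $\varphi\min_i|U\cap W_i|$ arcs from $W_1$ to $W_2$. Delete these arcs, remove from $W$ the side with fewer vertices of $U$, and repeat.

No remaining arc leaves the union of the removed sets $W_1$, and none enters the union of the removed sets $W_2$. If more than $|U|/4$ vertices of $U$ were removed, then at the first such moment one of these unions would contradict the hypothesis. So the process stops earlier. By max-flow min-cut, any two disjoint subsets of $U\cap W$ of equal size can then be matched with load $\lceil1/\varphi\rceil$. Now play the game. ∎

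### 2.1 A counterexample and its systems

Assume that Theorem 1.1 is false. Then there is a constant $0<\gamma<1/4$ such that, for infinitely many $n$, some digraph $D=D_n$ satisfies
$$\tau(D)=n,\qquad \nu(D)\le n^{1-2\gamma}.$$
Fix a minimum feedback vertex set $T$. After subdividing arcs, we may assume that $D$ has no loops and that the vertices of $D-T$ have integer *heights* increasing by one along every arc. A *layer* consists of the vertices of one height. A *lap* of a walk is a maximal subwalk in $D-T$.

**Asymptotic conventions.** All objects depend on $n$. We take $n$ large and freely pass to infinite sets of values of $n$. We write $x\lesssim y$ if $x\le n^{o(1)}y$, uniformly over the objects considered for a given $n$, and $x\approx y$ if also $y\lesssim x$.

A parameter is *slow* if it is $\approx1$. A *small slow* parameter is chosen small enough to outweigh all implicit factors fixed before it. A number is *polynomially large* if it is at least $n^{\Omega(1)}$.

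If a statement holds with loss $n^\varepsilon$ for infinitely many $n$, for every constant $\varepsilon>0$, then it holds with loss $n^{o(1)}$ for infinitely many $n$. We refer to this as *diagonalising*.

**Lemma 2.7.** *Let $U$ be a set of $M\lesssim n$ vertices of in- and out-degree one that meets all cycles of a multidigraph $H$. Suppose that $\operatorname{fas}(H)\gtrsim M$ and that $M/\nu(H)$ is polynomially large. Then an expander on some $U'\subseteq U$ is realised with load $\lesssim1$ in a subgraph $H'$ such that $|U\cap V(H')|\le2|U'|$ and $\nu(H')/|U'|\lesssim\nu(H)/M$.*

*Proof.* Let $\varphi$ be small slow. Split $H$ recursively along partitions that violate the hypothesis of Lemma 2.6, deleting the arcs in the sparse direction. This deletes $O(\varphi M\log M)\le\operatorname{fas}(H)/2$ arcs. Every remaining cycle lies in one final piece, so the pieces containing a cycle hold $\gtrsim M$ vertices of $U$. They are disjoint, so one of them has $\nu(H')/|U\cap V(H')|\lesssim\nu(H)/M$. It contains polynomially many vertices of $U$, and Lemma 2.6 applies. ∎

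**Definition 2.8.** A *system* consists of a multidigraph $G$ whose arcs are copies of arcs of $D$, a partition of $V(G)$ into *blocks*, and numbers $1\le b\lesssim n$ and $\Lambda\ge1$. Each block is disjoint from $T$ or is a single vertex. The *size* of a block is the number of arcs entering or leaving it. Writing $M$ for the number of arcs between blocks, we require $1\le M\lesssim n$ and that

- **(S1)** every block has size $\lesssim b$;
- **(S2)** every block has size $\lesssim\Lambda$, or all its vertices have degree $\lesssim1$;
- **(S3)** $\nu^*(G)\gtrsim M$; and
- **(S4)** $\Lambda\gtrsim b^\gamma$ and $\nu(G)\lesssim n^{-\gamma}M/\Lambda$.

Intuitively, we are looking for only $M/\Lambda$ cycles, so the large blocks are $\Lambda$ times wider than necessary. This spare width is used in Section 6.

**Lemma 2.9.** *Every system satisfies $b\gtrsim n^\gamma\Lambda$, and hence $\Lambda\gtrsim n^{\gamma^2}$. Moreover, there is a system that is* minimal *in the following sense: for no constant $\delta>0$ is there a system with parameter $bn^{-\delta}$ on an infinite subset of the values of $n$.*

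*Proof.* By (S3), cycles meeting $\lesssim1$ blocks carry weight $\gtrsim M$ in a fractional packing. Each block is met by weight $\lesssim b$. A greedy choice gives $\nu(G)\gtrsim M/b$, and (S4) gives the inequalities.

To obtain some system, split each vertex of $D$ into an arc, and give the original arcs multiplicity $n$. Apply Lemma 2.7 with the midpoints of the arcs representing $T$. The resulting paths have vertex load $\lesssim1$ in $D$. Their union is a system with $b=n$ and $\Lambda=n^\gamma$, where all vertices outside $T$ form one block.

Finally, consider the infimum of $\lim\log b/\log n$ over all systems on all infinite sets of values of $n$ for which the limit exists. By diagonalising, it is attained. ∎

## 3 Chains and ports

### 3.1 Routing in a chain

Chains are a relaxation of the paths of well-linked sets of [8, 9], which in turn adapt the path-of-sets systems of [3].

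**Definition 3.1.** A *chain* of *length* $t\ge2$ and *width* $w$ in a subgraph $H$ of $D-T$ is a sequence $A_0,\dots,A_t$ of $w$-element sets such that

- each of $A_1,\dots,A_{t-1}$ lies in a layer, and
- any two subsets of $A_{i-1}$ and $A_i$ of equal size can be matched by paths of $H$ with vertex load $\lesssim1$.

It is *layered* if $A_0$ and $A_t$ also lie in layers. We regard the $A_0$-$A_t$-paths of $H$ as part of the chain. The portion between $A_{i-1}$ and $A_i$ is a *link*.

All widths will be even, polynomially large and at most $n^{O(1)}$. Different links occupy different heights, except for the layers separating them. Subsets of the $A_i$ of equal size again form a chain. By convexity, supplies on $A_i$ and demands on a later $A_j$, of equal total and $\lesssim1$ per vertex, can be routed with vertex load $\lesssim1$. We use these facts without comment.

Let $t_0=O(\log^2n)$ bound the number of rounds of the game.

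**Lemma 3.2.** *In a chain of length $t_0$ and width $w$, each link contains $2w$ paths, called* wires*, with two starting at each vertex of its first set and two ending at each vertex of its last set, such that*

1. *the wires of a link form $\lesssim1$ linkages;*
2. *following random wires from any vertex of $A_0$, one reaches each vertex of $A_{t_0}$ with probability between $1/(2w)$ and $2/w$; and*
3. *in a link between two layers, the union of the wires has $n^{O(1)}$ vertices of in- or out-degree at least two.*

*Proof.* Associate with each $v\in A_{i-1}$ the vector of probabilities of reaching $v$ from the vertices of $A_0$. Bisect $A_{i-1}$ by Lemma 2.5, and bisect $A_i$ arbitrarily. Match each half of $A_{i-1}$ to each half of $A_i$. Whatever the four matchings are, this is a round of the game, so (2) holds.

An integral flow of vertex load $\kappa$ is a sum of $\kappa$ linkages, which gives (1). Choose these linkages, subject to their sets of ends, so that their union has as few arcs as possible. Every arc is then *essential* for one of them, meaning that this linkage cannot be rerouted within the union to avoid it.

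For (3), we argue as in the bound on merging paths in [14]. Suppose that two arcs enter $v$, essential for $\mathcal P$ and $\mathcal Q$, respectively. Cut both linkages at their common vertices, and call two pieces adjacent if they share their start or their end. The pieces form cycles and at most $4w$ paths under adjacency. Following $\mathcal Q$-pieces forwards and $\mathcal P$-pieces backwards gives a residual walk for $\mathcal P$, and vice versa.

An essential arc cannot be reversed by a closed residual walk. So the pieces at $v$ do not lie on a cycle of pieces. Nor can a path of pieces contain two such vertices $v,v'$ on the same $P\in\mathcal P$ and $Q\in\mathcal Q$: we could follow it from the earlier vertex to the later one and return backwards along $P$ or $Q$. Each pair of linkages thus accounts for at most $4w^3$ vertices. Out-degrees are symmetric. ∎

A *stage* consists of $4t_0$ consecutive links, with wires fixed in each quarter. The *traversal* of a sequence of stages starts at a uniformly random vertex and follows random wires. It uses a given wire with probability $1/(2w)$ and meets a given vertex with probability $\lesssim1/w$.

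Across a stage, we can also route between *prescribed pairs* with load $\lesssim1$, provided each vertex sends or receives $\lesssim1$. To do so, use Lemma 3.2(2) to route through a uniformly random intermediate vertex.

**Lemma 3.3.** *Let $\theta<1/100$. If a subgraph contains the traversal of $k$ stages with probability at least $1-\theta$, then it contains a chain of length $k$. Its sets are obtained from the boundaries of the stages by deleting at most $10\theta w$ vertices from each.*

*Proof.* Call a vertex on the boundary of a quarter *good* if, conditioned on visiting it, the traversal lies in the subgraph with probability at least $0.9$. Each boundary has at most $10\theta w$ other vertices.

Within the subgraph, a good vertex reaches all but $0.4w$ vertices of the next boundary with probability at least $1/(4w)$ each. The same holds backwards. Two good vertices that are two quarters apart therefore have $0.2w$ such vertices in common. They are joined by a unit flow bounded by a constant times the sum of their two conditional walks.

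Hence, we can send $1/w$ between all such pairs with vertex load $\lesssim1$. Doing this twice and rounding matches arbitrary sets of good vertices across a stage. ∎

The next lemma handles walks that leave a chain and later run into it again. It is a flow version of the analysis of backward jumps in [9, Section 4.1].

**Lemma 3.4.** *Let $k,\ell$ be slow, and consider a chain of width $w$ with more than $(\ell+1)k$ stages. Let $\mathcal R$ be a flow whose walks have at most $\ell$ laps and start in the last set, with weight $\lesssim1$ at each vertex. For every small slow $\theta$, one of the following holds.*

- **(R1)** *A subgraph of the first $k$ stages, called a* zone*, contains their traversal with probability at least $1-\theta$ and is met by walks of $\mathcal R$ of total weight at most $\theta w$.*
- **(R2)** *The chain contains a layered chain of length $k$ and width at least $w/2$, with a flow of value $\gtrsim w$ from its last set to its first set that meets it only at the ends. This flow consists of initial parts of walks of $\mathcal R$, with at most their weights, extended at both ends by paths in the original chain with load $\lesssim1$.*

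*Proof.* Let $W$ be the union of the wires. For $0\le j\le\ell$, let $B_j$ be the set at the end of stage $(\ell+1-j)k$. Let $\sigma$ be small slow and put $f=\theta\sigma w/2$.

Define a network $N_j$ as follows. The source sends to each $P\in\mathcal R$ up to the weight of $P$. From $P$, flow may pass to any vertex of $W$ on the first $j$ laps of $P$. It continues in $W$, with unit vertex capacities, and leaves through $B_j$, with capacity $\sigma$ per vertex. Let $r_j$ be the maximum flow value, so $r_0=0$.

A cut of capacity at most $f$ consists of walks of weight at most $f$, a set $S$ of at most $f$ vertices, and at most $\theta w/2$ exits.

**Case 1:** $r_\ell\le f$. Take a minimum cut. The traversals ending in $B_\ell$ that avoid $S$ and the exits in the cut form a zone. Only walks in the cut meet it, so (R1) holds.

**Case 2:** $r_\ell>f$. Take the least $j\ge1$ with $r_j\ge jf/\ell$, and a minimum cut of $N_{j-1}$. By Lemma 3.3, $W-S$ contains a chain from $B_j$ to $B_{j-1}$ that omits $\lesssim f$ vertices of each set. Remove the exits in the cut from its last set. Walks outside the cut then avoid this chain on their first $j-1$ laps.

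Take a maximum flow of $N_j$ and delete what passes through $S$ or through a walk in the cut. Value at least $f/\ell$ remains. Of this, only $\lesssim\sigma f$ ends at omitted vertices of $B_j$, and we delete it too. Trim the sets of the chain to equal size, keeping at least half of the remaining flow.

On lap $j$ and afterwards, this flow runs below the layer of $B_j$. Feed it from the last set of the new chain through the higher stages. This gives (R2). ∎

### 3.2 Finding a chain

Given a family of paths and a vertex set $X$, a *segment* in $X$ is a maximal subpath in $X$ of one of the paths. We write $c(X)$ for the number of segments in $X$.

A family of paths either contains a wide chain or can be cut cheaply into small parts. Our proof combines the random ranks of Cohen [5] with the random radius of Călinescu, Karloff and Rabani [1].

**Lemma 3.5.** *Let $\mathcal W$ be a family of $c\le n^{O(1)}$ paths in $D-T$ with vertex load $\lesssim1$, and let $\mathcal U\subseteq\mathcal W$. Let $Q\ge\max(t,\log^3n)$, with $c/Q^{60}$ polynomially large. Then the union of $\mathcal W$ has*

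- **(D1)** *a chain of length $t$ and width $\gtrsim c/Q^{60}$ from starts to ends of paths in $\mathcal U$; or*
- **(D2)** *an ordered partition $X_0,\dots,X_p$ with at most $c/Q$ backward arcs and $\sum c(X_i)=O(tc\log n)$. Each* inner *class $X_1,\dots,X_{p-1}$ meets at most $c/Q$ paths of $\mathcal W$, and $X_0\cup X_p$ meets at most $c/Q$ paths of $\mathcal U$.*

A path can re-enter a class only after a backward arc. Hence, if $\mathcal U=\mathcal W$, then $c(X_i)\le2c/Q$ for all $i$.

*Proof.* Regard the paths as arc-disjoint, using parallel arcs. We define $L=8t$ and $s=c/Q^6$.

We place *marks* of levels $0,\dots,L$, at most one of each level on each path. The marks of level 0 are at the starts of $\mathcal U$. Given the marks of level $k<L-1$, sweep through the heights $h$ in increasing order. The *position* of a path is its last vertex of height at most $h$, if there is one.

At each height, apply Lemma 2.4 with $C=cQ^8$ to the pairs formed by a mark of level $k$ and the position of a path that has no mark of level $k+1$. Call such a path *heavy* if at least $s$ of its pairs have distance less than 1. If at least $c/Q^2$ paths are heavy, give each of them a mark of level $k+1$ at its position. The marks that made it heavy are the *predecessors* of the new mark. In this event, a new *epoch* of level $k$ starts at $h$. Each level has at most $Q^2+1$ epochs.

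For level $L$, perform this step just once, with the ends of $\mathcal U$ as the positions.

**Case 1:** there are marks of level $L$.

All predecessor pairs can be routed together with load $cQ^{12}$. Apply Lemma 2.4 with $C=cQ^{30}$ to all pairs of marks of consecutive even levels. The resulting lengths have total at most $c/Q^{28}$. Call a predecessor pair *short* if its distance is less than $1/2$. At most $2c^2/Q^{16}=2s^2/Q^4$ predecessor pairs are not short.

Choose a uniformly random mark $x_L$ of level $L$, and let $x_{k-1}$ be a uniformly random predecessor of $x_k$. A given pair occurs with probability at most $s^{-2}$, so all steps are short with probability $1-o(1)$.

Let $S_i$ be the set of marks of level $2i$ forming short pairs with $x_{2i-1}$ and $x_{2i+1}$, as far as these exist. The probability that all steps are short and $|S_i|<c/Q^{14}$ is at most $c\cdot(c/Q^{14})/s^2=Q^{-2}$. So we may assume $|S_i|\ge c/Q^{14}$ for all $0\le i\le4t$. All pairs in $S_i\times S_{i+1}$ have distance less than 1 and are routed with load $cQ^{30}$.

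Each $a\in S_{2i}$ now has a unit flow to the uniform distribution on $S_{2i+1}$, and one from the uniform distribution on $S_{2i-1}$. For a random $a$, these flows put expected load $\lesssim Q^{58}/c$ on any vertex. Sample $c/Q^{60}$ marks independently from each $S_{2i}$. By Chernoff's bound, their flows put load $\lesssim1$ on every marked vertex, and on every vertex of the sets given by Theorem 2.2 for $(S_{2i},S_{2i+2})$.

Discard repeated vertices and trim the samples to equal size. Separating subsets $A',B'$ of consecutive samples requires $\gtrsim\min(|A'|,|B'|)$ vertices. By max-flow min-cut, the $2t+1$ samples have the matching property of a chain.

In particular, each vertex of one sample reaches each vertex of the next, so a layer lies between them. For every second pair of consecutive samples, match the two and record where the paths cross this layer. Together with the first and last sample, these sets yield (D1).

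**Case 2:** there are no marks of level $L$.

Add up the lengths obtained at the last height of every epoch and in the step for level $L$. This gives lengths $y$ of total $O(c/Q^5)$. All but $O(c/Q^5)$ paths have length less than $1/8$; call these *short*.

For $k<L$, let $H_k$ be the set of vertices within distance $1/2$ from at least $s$ marks of level $k$. A mark of level $k$ is *popular* if more than $c/Q^2$ short paths have a vertex outside $H_k$ within distance $1/4$ from it. A short path counts for fewer than $s$ marks, as one sees at its last vertex outside $H_k$. So there are $O(c/Q^3)$ popular marks in total.

Form an increasing list of *centres*: the unpopular marks of level 0 in random order, then the set $H_0$, then the unpopular marks of level 1 in random order, then $H_1$, and so on, ending with $H_{L-1}$. Choose $\xi\in[1/8,1/4]$ uniformly. Label each vertex by the last centre from which its distance is at most $\xi$. Unlabelled vertices come first in the order.

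We count changes of label along an arc $e=uv$. Fix a level, and let $S_v$ be the set of its unpopular marks whose distance to $v$ is at most $\xi$. Put $r_e=|S_u\setminus S_v|/|S_u|$, with $0/0=0$. Given $\xi$, this is the probability that the last mark of $S_u$ is lost. If the $i$-th closest mark is lost, then $|S_u|\ge i$. Hence $\mathbb E r_e=O(y_e\log n)$.

Writing $\mathsf H$ for harmonic numbers, the last mark of $S_v$ is new with probability
$$\frac{|S_v\setminus S_u|}{|S_v|}\le \mathsf H(|S_v|)-\mathsf H(|S_u|)+r_e\mathsf H(c).$$
The first two terms telescope along a path. Also, $e$ leaves the ball around $H_k$ with probability at most $8y_e$. So some outcome has $O(tc\log n)$ changes and at most $c/Q^3$ decreases of label.

Call a path *regular* if it is short, carries no popular mark and has no decrease. All but $O(c/Q^3)$ paths are regular. A class labelled by a mark meets at most $c/Q^2$ regular paths.

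For $k<L-1$, split the class of $H_k$ according to the epochs of level $k$. Suppose a regular path meets one of the resulting classes. It has no mark of level $k+1$ by the end of that epoch, since its label would otherwise be larger. It is therefore heavy at the last height of the epoch. There are fewer than $c/Q^2$ such paths. The splitting adds $O(tc)$ segments, including those on irregular paths.

Finally, let $X_0$ be the unlabelled class and $X_p$ the class of $H_{L-1}$. Regular paths of $\mathcal U$ avoid $X_0$, and those meeting $X_p$ were heavy in the last step. This proves (D2). ∎

### 3.3 Ports

**Definition 3.6.** A *port* of width $w'$ is a family of paths with vertex load $\lesssim1$ between two layers, whose union contains a chain of three stages and width $w'$ from the lower layer to the upper one. It is *$s$-fine* if its vertex set has a partition with at most $s$ segments in each part and $\lesssim w'$ segments in total.

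Disjoint ports inside a chain $A_0,\dots,A_t$ are *attached* if, for some $0<i<j<t$, there are pairwise disjoint paths from $A_i$ onto their first sets and from all of their last sets to $A_j$ that otherwise avoid the ports.

We define $k_0=12t_0+2$.

**Lemma 3.7.** *Consider a chain with $k_0$ stages and width $w$, and constants $0<\delta_1<\delta_2$ such that $wn^{-\delta_2}$ is polynomially large. The chain contains $R$ attached ports of a common width $w'$ such that*

- **(P1)** *$n^{\delta_1}\lesssim R\lesssim n^{\delta_2}$, $Rw'\approx w$, and the ports are $wn^{-\delta_1}$-fine; or*
- **(P2)** *$R=1$, $w'\gtrsim wn^{-\delta_1}$, and the port is $wn^{-\delta_2}$-fine.*

*Proof.* Put $s_i=wn^{-\delta_i}$. Fix a link outside the first and last stage, with wires $\mathcal W$ forming $\kappa\lesssim1$ linkages. We measure $c(X)$ with respect to a subfamily of $\mathcal W$ chosen below.

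Call $X$ *useful* if its segments contain a chain of length $t=24t_0\kappa+2$ and width $\gtrsim c(X)$. Each inner set of that chain has a $1/\kappa$ fraction of its vertices on one linkage. Two inner sets at least three stages apart choose the same linkage. So a useful set contains a port of width $\approx c(X)$, attached along wires of a single linkage.

Choose a slow $Q$ with $\log(t\log n)=o(\log Q)$. By Lemma 3.5, there is a $\zeta=o(1)$ with the following property.

> $(*)$ If $s_2<c(X)\le n^{O(1)}$ and $X$ is not useful, then $X$ has a partition with $\sum c(X_i)^{1+\zeta}<c(X)^{1+\zeta}$.

Let $\Phi(X)$ be the minimum of $\sum c(X_i)^{1+\zeta}$ over the partitions of $X$ with all $c(X_i)\le s_1$. Write $\Phi$ for its value on the whole link. By Lemma 3.2(3), $\Phi\le n^{O(1)}$.

Let $\theta$ be small slow and let $\lambda=\log^2n/(\theta w)$. Choose a non-empty $\mathcal W'\subseteq\mathcal W$ minimising $\ln\Phi+\lambda|\mathcal W\setminus\mathcal W'|$, and fix an optimal partition for it. At most $\theta w$ wires are omitted. Each remaining wire has at most $\lambda\Phi$ segments, since deleting it lowers $\Phi$ by at least their number.

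Call a part *large* if it has more than $s_2$ segments. By $(*)$, large parts are useful. Let $E=(4\Phi)^\zeta$, which is slow, and let $\theta'=\theta/(20E)$.

**Case 1:** in some link, the large parts contain at least $\theta'\Phi$ segments.

Keep $\gtrsim\Phi/\sigma$ large parts that have about the same number $\sigma$ of segments and whose ports are attached along the same linkage. Select each with probability $1/(10\lambda\Phi)$. With probability at least $1/2$, half of the attaching wires on each side of a selected part avoid all other selected parts. This yields $\approx w/\sigma$ attached ports of width $\approx\sigma$, so (P1) holds.

**Case 2:** Case 1 fails, and $\Phi>20Ew$ in some link.

Call $X$ *costly* if $\Phi(X)>c(X)^{1+\zeta}$; this forces $c(X)>s_1$. Inside a costly set $Y$, take a minimal costly $X$ with $c(X)\le c(Y)$. By $(*)$, it is useful. Removing a highest vertex shows that $\Phi(X)\le2c(X)^{1+\zeta}$.

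Starting with the union of the parts that are not large, remove such sets $X$ one at a time. Let $\Sigma$ be the sum of their values $c(X)$. While $\Sigma<\Phi/(10E)$, the remainder $Y$ has $c(Y)\le2w+\theta'\Phi+\Sigma$. It must be costly, since otherwise
$$\Phi\le E\theta'\Phi+Ec(Y)+2E\Sigma<\Phi .$$
So we reach $\Sigma\gtrsim\Phi$. The optimal partition cuts the removed sets into at most $\Phi+\Sigma$ segments. Hence, it cuts one of them, say $X$, into $\lesssim c(X)$ segments.

Whenever a part $P$ has $c(P\cap X)>c(P)$, add all of $P$ to $X$. Now every part meets $X$ in at most $s_2$ segments, and the total has not increased. This gives (P2).

**Case 3:** neither of the above holds.

In every link, also omit the at most $\theta w$ wires meeting a large part. By Lemma 3.3, the remaining wires of the middle $12t_0$ stages contain a chain of three stages and width at least $w/2$. Use the optimal partitions, with the vertices of the layers between links as singletons. This gives (P2). ∎

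## 4 Obtaining a closed chain

From now on, we fix a minimal system and define $k=4t_0(k_0+5)$.

A *closed chain* is a layered chain of length $k$ and width $w\lesssim b$, together with a linkage of $m\approx w/\Lambda$ paths from its last set to its first set, such that

- the paths meet the chain only at their ends and have $\lesssim m$ laps in total, and
- the union of the chain and the linkage has $\nu\lesssim n^{-\gamma}m$.

**Theorem 4.1.** *There is a closed chain.*

It suffices to find the outcome (R2) in $G$, with load $\lesssim1$, inside a subgraph with
$$\nu\lesssim n^{-\gamma}w/\Lambda. \tag{1}$$
Indeed, all degrees in $G$ are $\lesssim\Lambda$, so we can scale the flow down and round it to a linkage.

### 4.1 A network of chains

Apply Lemma 2.7 to $G$ and the midpoints of the arcs between blocks. Let $\mathcal E$ be the family of paths realising the expander, and delete the rest of $G$. From now on, $U$ is the vertex set of the expander, $M=|U|$, and $c(X)$ refers to $\mathcal E$. We still have $\nu(G)\lesssim n^{-\gamma}M/\Lambda$, and the blocks contain $\lesssim M$ segments.

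Fix a constant $0<\rho<\gamma/20$ and a slow length $t$, specified below. Let $K_0$ be slow and larger than $t\log^3n$ and all implicit factors so far. Put $K_{i+1}=K_i^6$. Let $L$ tend to infinity so slowly that $Q=n^{3\rho/L}\ge K_L^2$. Then $Q$ and $K_L$ are slow.

Blocks with $c(X)>bn^{-\rho}$ are *regions* of level 0. By Lemma 2.9 and (S2), their vertices have degree $\lesssim1$. The other blocks are *small sets*. All segments in blocks are *active*.

Consider a region $X$ of level $i$, and let $w_X\approx c(X)$ be the width in (D1) for its segments. A family of segments is *poor* if no chain of length $t$ and width $w_X$ in $G[X]$ leads from starts to ends of its members. As long as possible, remove a poor family of at least $K_i^{-3}c(X)$ active segments. The active segments that remain are *rich*.

Each of the at most $K_i^3$ poor families gives a partition as in (D2). The *children* of $X$ are the classes of the common refinement that lie in an inner class of at least one of these partitions. Each child has at most $2K_i^3c(X)/Q\le c(X)/\sqrt Q$ segments.

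At most $K_i^3c(X)/Q$ poor segments leave the union of the children; these are *lost*. Cut the other poor segments into segments of the children, and declare those active. A child is a region of level $i+1$ if it has more than $bn^{-\rho}$ segments, and a small set otherwise.

The regions form a laminar family with at most $L$ levels. Level $i$ has at most $K_iM$ segments. The regions and small sets inside $X$ have $\lesssim c(X)$ segments in total. Each path of $\mathcal E$ has been cut into *pieces*: rich segments, lost segments and active segments of small sets.

A *gate* is the midpoint of an arc by which a segment enters or leaves a region or small set. A chain in $X$ as above comes with $w_X$ entering and $w_X$ leaving gates. For each region, choose a maximal family of such chains, no two of which share both an entering and a leaving gate. It has at most $(c(X)/w_X)^2\lesssim1$ members, which we call *nodes*.

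For a node $v$, write $X(v)$ for its region and $c(v)=c(X(v))$. Then $\sum_vc(v)\lesssim M$, and there are $\lesssim n^\rho M/b$ nodes. Different nodes may intersect.

The digraph $\mathcal N$ has the gates and nodes as its vertices. Every node receives an arc from each of its entering gates and sends an arc to each of its leaving gates. Every active segment of a small set gives an arc between its two gates. A flow of load $\lesssim1$ in $\mathcal N$ can be realised in $G$ with load $\lesssim1$, by routing prescribed pairs through the nodes.

**Lemma 4.2.** *There are a slow $\ell$ independent of $t$, a set $U'\subseteq U$ of size at least $M/3$, and a random walk in $\mathcal N$ between any two vertices of $U'$, called a* route*, with the following properties. Every route has $\lesssim1$ arcs and at most $\ell$ laps. For uniformly random ends, each arc is used $\lesssim1/M$ times in expectation.*

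*Proof.* Let $S\subseteq V(\mathcal N)$ be such that both $S$ and its complement contain at least $M/8$ vertices of $U$. Let $F$ be the set of arcs leaving $S$. At least $M/10$ paths of $\mathcal E$ have a piece leading from $S$ to its complement. Only $o(M)$ pieces are lost.

Consider the rich pieces of this kind in a region $X$ of level $i$ whose gates are not incident with $F$. There are fewer than $K_i^{-3}c(X)$ of them. Otherwise they support a chain, which shares an entering and a leaving gate with a node, and one of the two corresponding arcs lies in $F$. Over all regions, these pieces number $o(M)$.

So at least $M/20$ pieces have a gate incident with $F$. Hence $|F|\ge\varphi M$, where the slow number $\varphi$ depends only on the load of $\mathcal E$.

Lemma 2.6 now gives a flow between all pairs of at least $M/2$ vertices of $U$, with weight about $1/M$ per pair and load $O(\varphi^{-1}\log^2n)$. Its walks have $\lesssim1$ arcs on average. Their average number of laps has a slow bound independent of $t$.

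Call a walk short if it exceeds neither bound by more than a large constant factor. Let $U'$ consist of the vertices for which two thirds of both the outgoing and the incoming weight are short. A route consists of two walks through a uniformly random intermediate vertex, conditioned on both being short. ∎

We now choose $t$ so that Lemma 3.4 applies to every node with $10^4\ell$ laps.

A *tour* is a closed walk formed by a route between two random vertices of $U'$ and a route back. By Chernoff's bound, we can fix $M$ tours with load $\lesssim1$. Let $\operatorname{vis}(v)\lesssim c(v)$ be the number of their visits to the node $v$. At least half of the tours visit a node. Otherwise, the others would form a system with the small sets as blocks, contrary to minimality.

The *departure* from a visited node $v$ is the following random walk. Choose a visit to $v$, follow its route to the end, and continue by a route to a uniformly random vertex of $U'$. *Arrivals* are defined symmetrically. By joining departures to arrivals, we can route any supplies and demands of equal total that are at most $\operatorname{vis}(v)$ at each node. This *standard flow* has load $\lesssim1$, and its walks have $\lesssim1$ arcs and at most $4\ell$ laps.

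A *passage* is the part of a tour between two consecutive nodes. It runs in small sets. If two passages are equal or share a vertex of $G$, we can follow the first and switch to the second. We call the resulting walk a *bridge*, from its *tail* node to its *head* node.

Fix a maximal family of bridges in which each passage is used at most once and at most $bn^{-10\rho}$ bridges lead from the nodes of one region to the nodes of any one region.

### 4.2 Few bridges

**Lemma 4.3.** *Suppose that, for every $\rho$, the family has fewer than $M/100$ bridges for infinitely many $n$. Then there is a closed chain.*

*Proof.* Call two regions *adjacent* if the limit $bn^{-10\rho}$ is attained for them in some direction. There are $O(n^{10\rho}M/b)$ adjacent pairs. By maximality, if two unused passages are equal or intersect, then the region where the first starts is adjacent to the region where the second ends.

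The *type* of a passage consists of its two nodes and its number of laps. The unused passages have $\lesssim n^{10\rho}M/b$ types. Discard every tour that

- has no node, or has a used passage,
- visits a node whose region is adjacent to more than $n^{11\rho}$ regions, or
- has a passage whose type occurs on fewer than $bn^{-11\rho}$ unused passages.

At least $M/3$ tours remain. Each has a node whose region intersects, or is adjacent to, the region of a node of only $bn^{O(\rho)}$ others. Greedily choose $Mn^{-O(\rho)}/b$ tours without such conflicts.

For each chosen tour, take its nodes and $bn^{-11\rho}$ unused passages of each of its types. Nodes taken for different tours are disjoint, and so are passages. A passage meets $\lesssim1$ regions. Keep each tour with a small slow probability, and delete passages meeting the region of a node of another kept tour. With probability at least $1/2$, a kept tour retains half of its passages of every type.

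We obtain $Mn^{-O(\rho)}/b$ disjoint subgraphs, so one has $\nu\le n^{-\gamma+O(\rho)}b/\Lambda$. In it, fix one node. The passages and nodes along the rest of the tour carry a flow of value $bn^{-O(\rho)}$ and load $\lesssim1$ from its last set to its first set, with at most $2\ell+1$ laps.

Diagonalise, letting $\rho$ tend to zero. The node now has width $w\approx b$, the flow has value $\gtrsim w$, and (1) holds. Apply Lemma 3.4. Outcome (R1) is impossible, since a zone contains all but $\theta w$ vertices of the first set. So (R2) holds. ∎

### 4.3 Sparse flows

For the rest of this section, we fix a $\rho$ for which there are at least $M/100$ bridges. We need many flows that use disjoint regions. The following lemma concentrates a flow on few nodes.

**Lemma 4.4.** *Let $f$ be a flow in $\mathcal N$ of value $\gtrsim M$ and load $\lesssim1$, whose walks are non-trivial, start and end at nodes, and have $\lesssim1$ arcs. Suppose that each first node draws a random* label *from a common set of size $\lesssim n^{2\rho}M/b$, no label having probability above $n^{-6\rho}$. Suppose the same for the last nodes. For every slow $p$, there is a random flow $g$ such that*

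1. *$\mathbb Eg\le f$ and $g\lesssim f$ on every arc, and for the amount starting or ending at every node;*
2. *each node is used with probability at most $p$; and*
3. *at either end, the total weights of the labels under $g$ and under $f$ have expected $\ell_1$-distance $o(|f|)$, where $|f|$ is the value of $f$.*

*The walks of $g$ have $\lesssim1$ arcs, with a bound independent of $p$.*

*Proof.* Make a copy of each node for each position in which it can occur among the nodes of a walk, and a separate copy for its use as a last node. At every copy, re-pair the incoming and outgoing subwalks in proportion to their weights. This preserves loads, and makes the past and the future of a walk independent given a copy on it. Write $f(v)$ for the weight through a copy $v$.

Let $p'\le p$ be small slow. Process the copies in order of non-increasing $c(v)$. If the current weight through $v$ is $x>0$, put $q=\min(1,p'x/c(v))$. Multiply the weights of all walks through $v$ by $\omega(v)$, which is $1/q$ with probability $q$ and 0 otherwise. If $x=0$, put $\omega(v)=1$.

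Every product of distinct factors $\omega(v)$ has expectation 1. A copy survives with probability at most $p'f(v)/c(v)$, which gives (2).

Let $Y$ be the current weight of one label, and let $Y_v\le n^{-6\rho}x$ be its part through $v$. Processing $v$ adds variance at most $Y_vn^{-6\rho}c(v)/p'$ to the martingale $Y$. Each walk has $\lesssim1$ copies, so the final variance is $\lesssim n^{-6\rho}b\,\mathbb EY$. By Cauchy–Schwarz, the expected $\ell_1$-error over all labels is $\lesssim Mn^{-2\rho}$.

It remains to bound loads. The final weight through $v$ is $f(v)F(v)\omega(v)B(v)$. Here $F(v)$ and $B(v)$ are the averages of the product of $\omega$ over the parts of a walk before and after $v$, respectively. Let $\theta$ be small slow. Call $v$ *tame* if
$$f(v)\ge\theta c(v),\qquad F(v),B(v)\ge\theta,\qquad f(v)F(v)\omega(v)B(v)\le\frac{c(v)}{p'\theta^2}.$$
Let $g$ consist of the walks on which every copy with $\omega>1$ is tame.

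The first condition costs expected weight at most $\theta c(v)$ at $v$. The second costs at most $2\theta f(v)$, since $\mathbb E[\omega(v)B(v)]=\mathbb E[F(v)\omega(v)]=1$.

For the third, suppose $\omega(v)>1$. Just after $v$ is processed, its weight is $c(v)/p'$. All later copies have smaller or equal $c$, so the variance computation above bounds the second moment of its final weight by $\lesssim c(v)/p'$ times the mean. The third condition thus costs $\lesssim\theta^2f(v)$. Altogether we lose $o(|f|)$ in expectation, which proves (3).

A tame copy has $F(v)\omega(v)\le K$ and $\omega(v)B(v)\le K$, where $K=1/(p'\theta^4)$. Consider a subwalk between consecutive copies. Condition on the last copy before it and the first copy after it with $\omega\ne1$, where these exist. This shows that its weight in $g$ is at most $K^2$ times its weight in $f$, proving (1). ∎

A flow may also run into the node at which it started. The next lemma removes this problem. Its mirror image, for last nodes, holds by symmetry.

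**Lemma 4.5.** *Suppose there is no closed chain. Let $g$ be a flow in $G$ of value $\gtrsim M$ and load $\lesssim1$. Suppose that each walk starts in the last set of a specified node, ends at a gate and has at most $1000\ell$ laps. For every small slow $\theta$, there is a flow $g'$ of value $\gtrsim M$ such that*

1. *$g'\le g$ on every arc, at every start and at every end; and*
2. *the start nodes of $g'$ have pairwise disjoint regions, and each contains a zone, as in (R1), that $g'$ avoids.*

*Proof.* Give each start node its own source. Re-pair the flow proportionally at every vertex of $G$, so that it becomes a Markov chain. Let $\sigma$ be small slow. Let $C(y)$ be the set of vertices from which the reversed chain ends at the source $y$ with probability at least $\sigma$.

This probability is a martingale for the reversed chain. By the maximal inequality, the weight of walks meeting $C(y)$ is at most $1/\sigma$ times the weight starting at $y$. So an average walk meets at most $1/\sigma$ sets $C(y)$. It also meets $\lesssim1$ regions. Keep the walks that have at most $10^4\ell$ laps and meet $\lesssim1$ of the sets $C(y)\cup X(y)$. They carry at least four fifths of the value.

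The walks leave $X(y)$ or end in it with total weight $\lesssim c(y)$. Run the reversed chain from each such event until it first leaves $C(y)$. This shows that the walks from $y$ that meet $X(y)$ at or after a vertex outside $C(y)$ have weight $\lesssim\sigma c(y)$.

For each $y$, apply Lemma 3.4 to the maximal initial parts in $C(y)$ of its kept walks.

**Case 1:** the nodes satisfying (R2) start at least a tenth of the flow.

Select each of them with a small slow probability. Retain a selected $y$ if its region lies in the region of no other selected node, and if half of its returning flow has a middle part avoiding $C(y')\cup X(y')$ for all other selected $y'$. A selected node is retained with probability at least $1/2$.

The retained nodes, with these halves of their flows, are pairwise disjoint. For some outcome, they have $\sum c(y)\gtrsim M$. One of them then satisfies (1), a contradiction.

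**Case 2:** otherwise.

Keep only walks that start at a node satisfying (R1) and avoid its zone. The second requirement costs $\lesssim(\theta+\sigma)M$. Select each node with a small slow probability. Keep a walk if its start node is selected and it meets the region of no other selected node. The expected value is $\gtrsim M$. ∎

### 4.4 Many bridges

*Proof of Theorem 4.1.* Assume that there is no closed chain. By Lemma 4.3, we are in the setting of Section 4.3. We construct a system with smaller blocks.

Let $\operatorname{in}(v)$ and $\operatorname{out}(v)$ count the bridges with head $v$ and tail $v$. Both are at most $\operatorname{vis}(v)$. Repeatedly deleting the bridges at nodes where they are scarce, we may assume that each of these numbers is 0 or $\gtrsim c(v)$, and that $\Omega(M)$ bridges remain.

A flow *covers* a node if the region of that node lies in the region of a node used by the flow. For a flow from Lemma 4.4, the covered nodes have expected total $\sum c(v)\lesssim pM$, with an implicit factor independent of $p$.

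**Step 1: two sparse flows.** Let $f$ be the standard flow with supplies $\operatorname{in}(v)$ and demands $\operatorname{out}(v)$. Label a first node by the tail of a random bridge entering it, and a last node by the head of a random bridge leaving it. Apply Lemma 4.4 twice independently, with a small slow $p_0$, to obtain $g_1$ and $g_2$.

Let $r_1(u)\operatorname{out}(u)$ be the weight of $g_1$ ending at $u$, and let $r_2(v)\operatorname{in}(v)$ be the weight of $g_2$ starting at $v$. Put weight $r_1(u)r_2(v)$ on each bridge from $u$ to $v$. Extend it proportionally by a *first half* from $g_1$ and a *second half* from $g_2$. The resulting flow has load $\lesssim1$. By independence and Lemma 4.4(3), its first and second halves differ from $g_1$ and $g_2$ by expected total weight $o(M)$.

Call a node *exposed* if its departure or arrival visits a node covered by $g_1$ or $g_2$ with probability above $1/100$. In expectation, the exposed nodes have $\sum\operatorname{vis}(v)\lesssim p_0M$. Delete a walk if

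- its first half uses a node covered by $g_2$, or its second half uses a node covered by $g_1$;
- one of its halves has more than $1000\ell$ laps; or
- the label of its first node, or of its last node, is exposed with probability above $1/2$.

For some outcome, value $\Omega(M)$ remains. The regions of the nodes on first halves are now disjoint from those on second halves.

**Step 2: ports and strands.** Realise the halves in $G$. Apply Lemma 4.5 to the first halves, starting at the exits of their first nodes. Then apply its mirror image to the second halves. After each application, scale the other halves down to match at the middle bridges. Value $\gtrsim M$ remains.

By Lemma 3.3, each zone contains a chain of length $k$. Apply Lemma 3.7 to these chains with $\delta_2=\rho$. Consider the first nodes. Either, for some $\delta_1$, those satisfying (P1) carry half of the flow for infinitely many $n$, or we can diagonalise (P2) as $\delta_1$ tends to zero. Do the same for the last nodes. Thus, for some constant $0<\delta\le\rho$, we may assume that every zone has $\lesssim n^\rho$ attached $bn^{-\delta}$-fine ports, whose total width is $\approx$ the width of its node.

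The chain in the zone of a first node $y$ contains almost all of the first set of $y$. So at least $\operatorname{in}(y)/4$ bridges with unexposed tails enter it. Extend the flow backwards through $y$ and its ports, spreading it evenly over these bridges. Do the same at the last nodes.

Contract the ports, and keep separate copies of the parts of the flow that are delimited by bridges and ports. Different parts meet only in small sets or at their ends. Scale down by a slow factor and round, with capacity one on each bridge, each arc and each vertex outside small sets and ports. We obtain a set $S$ of $\gtrsim M$ *strands*, each running through
$$\text{first bridge},\quad\text{first port},\quad\text{middle bridge},\quad\text{last port},\quad\text{last bridge}.$$
They are disjoint outside small sets and ports. There are $\lesssim n^{2\rho}M/b$ ports. After repeatedly discarding ports with few strands, we may assume that each port has at least $bn^{-3\rho}$ strands and that $|S|$ is even.

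**Step 3: an expander on the strands.** We play the game on $S$. Each matching is built in $O(\log\log n)$ *rounds*, each of which matches half of what is left, until fewer than $|S|/\log^3n$ strands are unmatched. Those are matched by fictitious arcs. Let $p$ be small slow, chosen after Step 2.

Suppose that a round has to match $X$ to $Y$. If a last port contains $x$ strands of $X$, spread a supply of $x$ evenly over the last bridges of all its strands, and pass it on to their heads. Define demands from $Y$ symmetrically, and take the standard flow.

Delete the walks that use a node covered in Step 1 or in an earlier round. The ends of the flow are unexposed, so this loses at most $(2/100+o(1))|X|$. Also delete walks at end nodes whose supply or demand is below $bn^{-3\rho}$, which loses $o(|X|)$.

Label each end node by a port, in proportion to the contributions of the ports. A port contributes at most $bn^{-10\rho}$ to a node, so Lemma 4.4 applies with $p$. Extend the resulting flow proportionally over the bridges. After deleting weight $o(|X|)$, no port exceeds its supply or demand.

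Divide by a slow integer $K$ and round. Here we replace the used nodes by the union of their chains in $G$, with unit vertex capacities, and give all other arcs and bridges capacity one. We obtain at least $|X|/(2K)$ *connections* that are disjoint outside small sets, with at most $x/K$ at a port of supply or demand $x$. Each connection serves to match $K$ strands of its last port to $K$ strands of its first port.

The regions of a round do not lie in regions of earlier rounds, but they may contain them. Discard a strand or connection if it uses a node that a later round covers. In expectation, a round discards $\lesssim pM$ strands.

For connections, take the number of entries into nodes as the cost when rounding. An average connection then enters $\lesssim1$ maximal regions of its round, with a factor independent of $p$. A later round covers one of its nodes only by containing such a maximal region. So it discards an expected fraction $\lesssim p$ of the connections.

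By Markov's inequality, we can choose each round so that all these estimates hold up to polylogarithmic factors. In the end, only $o(|S|)$ arcs of the expander are fictitious or depend on something discarded.

**Step 4: the new system.** By Theorem 2.1, the other arcs carry a fractional cycle packing of value $\gtrsim M$. Realise it along strands and connections, routing prescribed pairs through the ports. The load is $\lesssim1$. Let $G'$ be the union of the paths and ports used.

As blocks, take the small sets, the parts of the ports with the small sets removed, and the remaining maximal subpaths, which are pairwise disjoint. There are $\lesssim M$ arcs between blocks.

Only $\lesssim n^{\delta/2}M/b$ parts of ports have more than $bn^{-\delta/2}$ arcs to or from small sets. Inside their ports, they carry weight $\lesssim Mn^{-\delta/2}$ of the packing, so we can delete them from the ports. Then $G'$ is a system with parameters $bn^{-\delta/2}$ and $\Lambda$. This contradicts minimality. ∎

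## 5 Patterns with many cycles

In this section, $n$ is the length of a permutation. We represent a permutation by points in the plane with distinct coordinates. A set of points defines the permutation that sends the $i$-th lowest point to the $i$-th point from the left. Up to inversion, the subsets give exactly the patterns.

A family of *cells* is a family of subsets with pairwise disjoint horizontal ranges and pairwise disjoint vertical ranges. Cells are permuted in the same way as points. If we keep equally many points in all cells of each cycle of cells, then the points are sent from cell to cell, the $i$-th lowest in one going to the $i$-th from the left in the next.

*Proof of Theorem 1.2.* Let $F(n)$ be the largest number of cycles that can always be attained. Let $\alpha=\liminf\log F(n)/\log n$, and assume that $\alpha<1$. Take a sequence of point sets in which no subset has more than $n^{\alpha+o(1)}$ cycles.

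Suppose that there are $N$ cells, each containing a monotone sequence of $g$ subcells with $z$ points each. Choose a family of these cells with $F(N)$ cycles. Going round such a cycle permutes the $g$ subcells monotonically, so it contains at least $g/2$ cycles of subcells. Going round a cycle of subcells permutes $z$ trajectories, and some of them form $F(z)$ cycles. Hence $F(N)F(z)g\lesssim n^\alpha$. Since $Ngz\le n$, this implies
$$Ngz\lesssim n\,g^{-(1-\alpha)}. \tag{2}$$

Let $r=n^\eta$ for a small constant $\eta>0$. All exponents of $r$ below are independent of $\eta$.

**Claim 5.1.** *For every $a$ there is an $a'$ such that the following holds. Suppose that $N$ cells have $z\ge r^{a'}$ points each, and that $Nz\ge n/r^a$. Then all but $N/10$ of them contain both an increasing and a decreasing sequence of $r^4$ subcells with at least $z/r^{a'}$ points each.*

*Proof.* Put $h=r^4$. Cut a cell into $g$ columns and $g$ rows of $z/g$ points. The boxes with at least $z/(2g^2)$ points hold half of the points. If no $h$ of them form an increasing sequence, they split into fewer than $h$ weakly decreasing sequences, each with fewer than $2g$ boxes.

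In that case, the boxes with at least $z/(8gh)$ points hold a quarter of the points. One of the sequences has $z/(4h)$ points in such boxes. Greedily choose $g/(8h)$ of these boxes in distinct rows and columns. They form a decreasing sequence of subcells.

The other direction is symmetric. If more than $N/10$ cells fail and $g$ is a sufficiently large power of $r$, we contradict (2). ∎

Let $t=r^4$. By applying the claim twice, we find an increasing sequence of $t-1$ cells with a further cell below and to the right of it. These $t$ *windows* form a single cycle of cells, and we may assume that each has $n'=n/r^{O(1)}$ points.

We will choose $m=n/r^C$ points in each window, for a sufficiently large constant $C$. This defines $m$ trajectories through the windows. Colour some of them red and some blue. Between two windows, their order gives a word of length $m$. The word is *$N$-mixed* if it has $\gtrsim N$ disjoint intervals, each containing $\gtrsim m/N$ letters of both colours.

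**Claim 5.2.** *If $N\le m/r^2$, an $N$-mixed word can be made $Nr$-mixed using at most $2r$ windows.*

*Proof.* For some $N_0\approx N$ with $N_0\le N$, we can partition the word into at most $3N_0$ intervals of length at most $2m/N_0$. We do this so that at least $N_0/2$ of them are *good*, meaning that they have $h\gtrsim m/N$ letters of both colours.

Cut the next window into $N'=100N_0$ columns and as many rows, with $z=n'/N'$ points each. Call a point *light* if its box has at most $z/r^2$ points.

**Case 1:** at most half of the points are light.

Greedily choose $N'/4$ boxes in distinct rows and columns with more than $z/r^2$ points each. By repeated use of Claim 5.1, at least $3N_0$ of them contain an increasing pair of subcells, of which the first contains a decreasing and the second an increasing sequence of $r$ subcells. For large $C$, each of these last subcells has at least $2m/N_0$ points.

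Assign the intervals to these boxes in order. Regard each interval as $r$ pieces of almost equal length. Placing an initial sequence of pieces in the decreasing sequence and the others in the increasing one reverses the order of that initial sequence. The intervals and pieces stay intact as sets.

With $2r$ such reversals, the pieces can be put in any order. A good interval has $\gtrsim r$ pieces with $\gtrsim h/r$ red letters, and likewise for blue. If this case occurs $2r$ times in succession, we put these pieces next to each other in pairs and are done.

**Case 2:** more than half of the points are light.

Assign the intervals in order to columns with at least $z/4$ light points. For a good interval of length $g$, divide $z/4$ light points of its column into $3g$ consecutive groups of equal size. Choose a uniformly random shift $j\in\{0,\dots,2g\}$, and send the $i$-th letter to a random point of group $i+j$. Make all choices independently.

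Each point in the middle $g$ groups receives a red letter with probability at least $h/z$. Cut every row into $r$ strips of $z/r$ points. Then $\Omega(N'r)$ strips contain $\Omega(z/r)$ middle points. Each of these strips receives $\Omega(h/r)$ red letters in expectation.

Let $Y$ be the contribution of one interval to such a strip. Its column has at most $z/r^2$ light points in the strip, so $\mathbb EY^2=O(1+g/r^2)\,\mathbb EY$. Since $g\lesssim h$ and $h\gtrsim r^2$, Chebyshev's inequality shows that the strip receives $\Omega(h/r)$ red letters with probability $1-o(1)$. The same holds for blue. So the word becomes $Nr$-mixed for some outcome. ∎

Given disjoint sets of $\gtrsim m$ red and blue trajectories, apply Claim 5.2 at most $1/\eta$ times. We obtain $\gtrsim m/r^2$ disjoint intervals of length $\lesssim r^2$ that contain both colours. Match one red and one blue trajectory in each, and call these intervals *junctions*.

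Repeating this $\lesssim r^2$ times matches all but $m/\log^3n$ trajectories across any given bisection. We can therefore play the game with $\lesssim r^3<t$ windows. We obtain an expander on the trajectories in which all but $o(m)$ arcs join two trajectories that share a junction. Choose the points in the remaining windows arbitrarily.

Form a multidigraph whose vertices are the positions between consecutive windows, including those between the last and the first. Its arcs are the $mt$ chosen points. Contract each junction. The result is Eulerian and has degrees $\lesssim r^2$.

In any ordering of its vertices, take an initial segment containing half of the $m$ starting positions. By expansion, $\gtrsim m$ trajectories cross this cut. Half of the crossing arcs point backwards, so the feedback arc number is $\gtrsim m$. Theorem 2.1 gives a fractional packing of value $\gtrsim m$ on cycles of length $\lesssim t$. A greedy choice gives $\gtrsim m/(tr^2)$ vertex-disjoint cycles.

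Keep only the points on these cycles. Each junction is an interval and is used at most once, so the permutation of the kept points has exactly these cycles. Thus $n^\alpha\gtrsim n/r^{C+6}$, a contradiction for small $\eta$. ∎

We will use Theorem 1.2 in the following form.

**Lemma 5.3.** *Let $s=R^5$. Consider a multiset of $m$ pairs $(o,c)\in[s]\times[R]$ in which every $o$ occurs equally often. There is a non-decreasing map $\phi:[s]\to[R]$ such that the multidigraph with arcs $(\phi(o),c)$ has feedback arc number at least $mR^{-o(1)}$.*

*Proof.* Fix $0<\varepsilon<1/2$ and let $h=R^{1+\varepsilon}$. Suppose that each $\phi$ has an ordering of $[R]$ in which fewer than $mh^{-\varepsilon/4}$ arcs fail to go forwards.

Sample $h$ pairs independently. There are at most $(s+1)^R$ maps, and $h^{1-\varepsilon/4}\ge R^{1+\varepsilon/2}$. By Chernoff's bound, we may assume that the sample has feedback arc number at most $6h^{1-\varepsilon/4}$ for every $\phi$. We may also assume that its values $o$ are distinct.

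Regard the sample as a point set, breaking ties in $c$ arbitrarily. By Theorem 1.2, some subset has $h^{1-o(1)}$ cycles. Let $\phi$ send the $i$-th smallest $o$ in this subset to its $i$-th smallest $c$, and extend it to a non-decreasing map. The cycles become arc-disjoint closed walks, a contradiction for large $R$. ∎

## 6 Refining a closed chain

**Theorem 6.1.** *If there is a closed chain, then there is a system with parameter $bn^{-\delta}$ for some constant $\delta>0$.*

The plan is to split one part of the chain into ports and to realise the map $\phi$ of Lemma 5.3 in another part. The second part loses a polynomial factor in width. We can afford this, since it has to carry only $m\approx w/\Lambda$ paths.

### 6.1 An order-preserving router

A polynomial construction of a related kind appears in the third stage of [2]. We give a direct proof of the statement we need.

**Lemma 6.2.** *There is a constant $C$ such that the following holds for $2\le s\le z$ and $q\ge z^C$. Suppose that $q$ disjoint paths, called* lanes*, run through a layered digraph. Suppose that its layers are divided into $q^C$ consecutive sections, in each of which the start of every lane reaches the end of every lane. Then there are ordered sets $I$ and $O$ of sizes $z$ and $s$, each in one layer, such that every $s$-subset of $I$ is joined to $O$ by an order-preserving linkage.*

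*Proof.* For each section, put an arc from lane $i$ to lane $j$ if a path in the section joins them while internally avoiding all lanes. This digraph is strongly connected. A *configuration* places $s$ labelled tokens on distinct lanes. In each section, we may move one token along an arc to a free lane. The tokens then trace disjoint paths.

Group the sections into *periods* of $2z^2$ sections. The *graph* of a period is the underlying undirected graph of the union of their digraphs.

**Case 1:** the graph of some period contains a path of $2z$ vertices of degree two.

By strong connectivity, each section of the period has all forward arcs of the first half of this path, or all backward arcs of the second half. So one directed path on $z$ lanes is present in $z^2$ sections. Let $I$ consist of these lanes at the start of the period, and let $O$ consist of the last $s$ of them at its end. Push the tokens along the path.

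**Case 2:** there is no such period.

We show that any configuration reaches more than half of all configurations within the first half of the periods. By symmetry, any two configurations are then joined, and $I$ and $O$ can be chosen arbitrarily in the first and last layer.

The set of reachable configurations only grows, and has at most $q^s$ members. For any constant $C'$, a large enough $C$ therefore gives a period in which it grows from $S$ to $S'$ with $|S'\setminus S|\le q^{-C'}|S|$. A sequence of moves along arcs of this period that starts in $S$ and leaves $S$ must visit $S'\setminus S$.

Fix a spanning tree of the graph of the period. Each lane $i$ lies in a connected set $\Gamma(i)$ of $O(z)$ lanes containing a vertex and three of its neighbours. Two tokens can be rearranged arbitrarily in a connected graph with such a vertex.

Call a configuration *spread* if no two tokens are adjacent in the tree, and no token lies in the set $\Gamma(i)$ of another token's lane. A uniformly random set of $s$ lanes is spread with probability $1-O(s^2z/q)$.

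From each configuration, perform the following random sequence of moves, ignoring directions for now.

1. Write a uniformly random permutation of the lanes as a product of at most $q^2$ transpositions along tree edges. For each transposition, move a token if exactly one of its two lanes is occupied. Each step is a bijection on configurations, and the occupied set becomes uniformly random.
2. Move the tokens, one after another, along the tree to independent uniformly random lanes. Abort if one of the $s+1$ configurations between these journeys is invalid or not spread. To pass a token at lane $i$, use $\Gamma(i)$ and the two neighbours of $i$ on the way, and put that token back.

From every start, we abort with probability at most $1/4$. During a journey, at most two tokens are displaced at any time. Hence, summed over all starts, each configuration is visited $q^{O(1)}$ times in expectation.

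To move against an arc, take a directed cycle of length $j$ through it. Moving the free lane one step backwards along this cycle is a legal move or no move at all. Doing so $j(j-1)$ times is the identity, so one repetition fewer gives the desired move. Each step is injective, so the bound $q^{O(1)}$ persists.

Let $\mu$ be the fraction of all configurations that lie in $S$. Counting the sequences that start in $S$ and end outside it gives $(3/4-\mu)|S|\le q^{O(1)}|S'\setminus S|$. For large $C'$, it follows that $\mu>1/2$. ∎

### 6.2 From ports to a system

Consider a port with chain $B_0,\dots,B_t$ of width $w'$. Let $\Lambda'\ge1$ be an integer such that $w'/\Lambda'$ is polynomially large. Send one unit from each vertex of $B_{t-2}$ to a set of $w'/(2\Lambda')$ vertices of $B_{t-1}$, with vertex load $\lesssim\Lambda'$.

Theorem 2.3 turns this flow into disjoint in-trees with $\lesssim\Lambda'$ leaves each. So $\approx w'/\Lambda'$ of them have at least $\Lambda'$ leaves, and we trim these to exactly $\Lambda'$ leaves. Symmetrically, we obtain $\approx w'/\Lambda'$ disjoint out-trees with roots in $B_1$ and $\Lambda'$ leaves each in $B_2$. We call these the *$\Lambda'$-trees* of the port.

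**Lemma 6.3.** *Let $0<\delta\le\gamma/2$ and $\Lambda n^{-\gamma\delta}\lesssim\Lambda'\lesssim\Lambda$. Suppose that a closed chain contains*

- *disjoint $bn^{-\delta}$-fine ports of total width $\lesssim m\Lambda'$, with their $\Lambda'$-trees; and*
- *a linkage with $\lesssim m$ laps in total, from roots of in-trees to roots of out-trees, that otherwise avoids each port between the layers of $B_1$ and $B_{t-1}$.*

*If contracting the ports gives a multidigraph with $\nu^*\gtrsim m$, then there is a system with parameters $bn^{-\delta}$ and $\Lambda'$.*

*Proof.* Keep each port between $B_2$ and $B_{t-2}$. Give each tree arc a multiplicity equal to the number of leaves it serves, and give the linkage multiplicity $\Lambda'$.

As blocks, take the parts of the kept portions of the ports, the trees without their leaves, and the remaining laps and vertices of $T$ on the linkage. Blocks of the first kind have size $\lesssim bn^{-\delta}$ and degrees $\lesssim1$. The others have size at most $2\Lambda'\lesssim bn^{-\delta}$. There are $\lesssim m\Lambda'$ arcs between blocks.

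Multiply the fractional packing by $\Lambda'$, spread it evenly over the leaves, and route the prescribed pairs through the ports. This gives $\nu^*\gtrsim m\Lambda'$. Finally, $\Lambda'\gtrsim(bn^{-\delta})^\gamma$ and $\nu\lesssim n^{-\gamma}m$, so (S4) holds. ∎

*Proof of Theorem 6.1.* Assume that there is no such system. Recall that $n^\gamma\lesssim m\lesssim wn^{-\gamma^2}$. We first note the following.

> $(**)$ For $0<\delta\le\gamma/2$, no $bn^{-\delta}$-fine port of width $w'\gtrsim wn^{-\gamma\delta}$ is attached to the chain, or to a chain running inside it between two of its inner sets.

Otherwise, take $\Lambda'=w'/m$. Route a flow of value $\gtrsim m$ from the roots of the in-trees, through the back-linkage, to the roots of the out-trees. Round it and apply Lemma 6.3.

Reserve $k_0$ stages at the beginning of the chain for Step 3. We define $a=\gamma^3/100$.

**Step 1: a long chain.** Concatenate the wires of three later inner stages into $2w$ paths. Apply Lemma 3.5 to all of them, with $Q=n^{a/61}$ and $t=n^\eta$.

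If (D2) occurs infinitely often for every small $\eta>0$, then diagonalising gives a $bn^{-a/62}$-fine port of width $w$, contrary to $(**)$. So, for some $0<\eta\le a/61$, these stages contain a chain of length $n^\eta$ and width $wn^{-a}$.

**Step 2: a router made of ports.** Divide the long chain into groups of $k_0$ stages. Apply Lemma 3.7 to each group with $\delta_1=a$ and $\delta_2=2a/\gamma$. By $(**)$, outcome (P1) holds. Each group therefore has $\gtrsim n^a$ ports of width at least $mn^{\gamma^2/2}$.

Let $q=n^{\eta/(3C)}$, where $C\ge2$ is the constant of Lemma 6.2. Keep alternately $q$ and $q+1$ ports in consecutive groups, and put $u=2mq(q+1)$. By rounding, join consecutive groups by a linkage with exactly $u(q+1)$ paths at each of the $q$ ports and exactly $uq$ paths at each of the $q+1$ ports.

Let $H$ be the layered digraph on the ports in which two ports are joined by an arc if at least $m$ of these paths join them. Between consecutive groups, this ignores at most $u/2$ paths. Counting paths shows that

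- every non-empty set of $j$ ports in a group of size $q$ has at least $j+1$ out-neighbours, and
- every set of $j\le q$ ports in a group of size $q+1$ has at least $j$ out-neighbours.

By Hall's Theorem, $H$ has $q$ lanes. Moreover, every vertex reaches all vertices $2q+2$ layers later. So Lemma 6.2 applies to $H$.

**Step 3: the new ports.** Apply Lemma 3.7 to the reserved stages with $\delta_2=\eta/(30C^2)$ and $\delta_1=\gamma\delta_2$. By $(**)$, we obtain $R$ ports as in (P1), where $R$ is polynomially large. We call them *colours*. Equip them with $\Lambda'$-trees for $\Lambda'=w/m$. Each colour has $\approx m/R$ trees of either kind.

Put $s=R^5$ and $z=sR^2$, so that $z^C\le q$. Let $I$ and $O$ be the ordered sets of ports given by Lemma 6.2.

Put $u'=2mRz$. Choose a linkage from the last sets of the colours to the ports of $I$, with $u'z/R$ paths at each colour and $u'$ paths at each port of $I$. As above, Hall's Theorem lets us assign $z/R=sR$ ports of $I$ to each colour, such that each port receives at least $m$ paths from its colour.

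Read $I$ in order until some colour has appeared $s$ times. Keep these $s$ ports, disregard this colour from now on, and start counting afresh. In this way, we obtain $R$ successive groups of $s$ ports, one group for each colour. Number the colours in this order.

For every non-decreasing $\phi:O\to[R]$, we can now choose $|\phi^{-1}(c)|$ ports from the group of each colour $c$ and link them to $O$ in $H$. This connects each $o\in O$ to the colour $\phi(o)$. The connections of different colours are disjoint in $D$, and each can carry value $m$ with vertex load $\lesssim1$.

**Step 4: closing the cycles.** By rounding, find a linkage $\mathcal B$ of $\gtrsim m$ paths from the last sets of the ports in $O$, through the rest of the chain and the back-linkage, to the roots of the out-trees. Choose it with equally many paths at each port of $O$.

Each path of $\mathcal B$ gives a pair $(o,c)$. By Lemma 5.3 and Theorem 2.1, there is a non-decreasing $\phi$ for which the arcs $(\phi(o),c)$ carry a fractional cycle packing of value $\gtrsim m$. Let $x(c,c')$ be its total load on the arcs from $c$ to $c'$. The load leaving a colour equals the load entering it, and is therefore $\lesssim m/R$.

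For each colour $c$, route these loads from the roots of its in-trees, through its connections, to the starts of the corresponding paths of $\mathcal B$. The vertex load is $\lesssim1$. Divide by a slow $K$ and round, separately for each colour, so that $\lfloor x(c,c')/K\rfloor$ paths continue to each $c'$.

Together with the corresponding paths of $\mathcal B$, this gives a linkage with $\lesssim m$ laps. After contracting the colours, its feedback arc number is $\gtrsim m$, as the floors lose only $R^2$. Lemma 6.3 with $\delta=\delta_1/2$ now gives a system, a contradiction. ∎

### 6.3 The packing theorem

*Proof of Theorem 1.1.* If the theorem is false, then Lemma 2.9 gives a minimal system. By Theorem 4.1, there is a closed chain. By Theorem 6.1, the system is not minimal, a contradiction. ∎

## 7 Conclusion

Theorem 1.1 determines the exponent in Younger's conjecture. Since the proof takes limits, it gives no explicit estimate for the $o(1)$ term, and the exact order of growth remains open.

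**Question 7.1.** Is there a constant $c$ such that every digraph satisfies $\tau=O(\nu\log^c(\nu+1))$? Can one take $c=1$?

The corresponding question for Theorem 1.2 is a natural first step.

**Question 7.2.** Does every permutation of length $n$ contain a pattern with $n/\log^{O(1)}n$ cycles?

Finally, Corollary 1.3 approximates the number $\nu(D)$, but does not produce the cycles.

**Question 7.3.** For fixed $\varepsilon>0$, can $\Omega(\tau(D)^{1-\varepsilon})$ disjoint cycles be found in polynomial time?
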